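# Newton path following in worst-case polynomial time: an algorithmic Bézout theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that following Newton paths from a suitably randomized start solves every square system of complex homogeneous polynomials in polynomial time. More generally, let $E$ be a sum of $n$ line bundles of nonnegative multidegree over an $n$-dimensional product of projective spaces, with nonzero Euler number. For every holomorphic section of $E$, we find a point of residual $\varepsilon$ in expected time polynomial in $n$, the degree and $\log(1/\varepsilon)$. For every nonsingular homogeneous system with integer coefficients, we find an approximate zero in Smale's sense in expected polynomial time. This is a randomized worst-case solution of Smale's 17th problem. It also follows that the search class MHS, and quantum SAT with a system of distinct representatives, lie in zero-error randomized polynomial time.

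## 1. Introduction

Weigl and Schiela [WS] develop Newton's method for mappings into vector bundles and prove local superlinear convergence. To globalize the method, they follow *Newton paths*, along which the residual, transported back to a fixed fibre, shrinks linearly. They prove that such a path exists for a short time and that their line search terminates. They do not prove that a zero is reached, or bound the cost of reaching one.

We answer both questions for a basic class of bundles in which topology guarantees a zero. We use Newton paths for a particular transport, a random start, and a high-order predictor in place of damping.

### Setting

Let $X=\mathbb P^{n_1}\times\dots\times\mathbb P^{n_r}$ over $\mathbb C$, with $n_k\ge1$ and $n=\sum n_k$. Put $V=\bigoplus_k\mathbb C^{n_k+1}$, and let $S\subset V$ be the product of the unit spheres. Points of $X$ are represented in $S$, and $\operatorname{dist}$ is the least Euclidean distance between representatives.

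A *form* of multidegree $e\in\mathbb N^r$ is a polynomial on $V$ that is homogeneous of degree $e_k$ in the block $x_k$. Its norm is its maximum modulus on $S$. A *system* $f=(f_1,\dots,f_n)$ consists of forms of multidegrees $d_i=(d_{i1},\dots,d_{ir})$ and total degrees at most $d$. We put $\|f\|=\max\|f_i\|$.

A system is a section of $E=\bigoplus_i\mathcal O(d_i)$. The Euler number $D=c_n(E)$ is its *Bézout number*; for $r=1$ it is $d_1\cdots d_n$. By the multihomogeneous Bézout theorem, $f$ has a zero whenever $D>0$, and it has exactly $D$ zeros if all its zeros are nondegenerate. For example, the generalized eigenproblem of [WS] is the system $u_0B_0x=u_1B_1x$ on $\mathbb P^{m}\times\mathbb P^1$.

Algorithms are probabilistic Turing machines, and time means bit operations. They receive the multidegrees and an oracle that evaluates $f$ at a rational point to a requested number of bits. This covers dense input, sparse input, and any other representation that can be evaluated in polynomial time. The symbol "poly" denotes a universal polynomial.

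### Previous results

Smale's 17th problem [S2] asks for an approximate zero, when $r=1$, in polynomial time *on average over random $f$*. Following Shub and Smale [SS], it was solved with randomization by Beltrán and Pardo [BP] and deterministically by Lairez [L1]. Faster and structured average-case algorithms are given in [L2, BCL].

Much less was known for an arbitrary input.

* Worst-case algorithms, such as Renegar's [R], take time exponential in $n$, even for quadratic equations.
* Bürgisser and Cucker [BC] bound the expected number of Newton steps by $O(d^3nN\mu_{\max}^2)$. Here $N$ is the number of coefficients and $\mu_{\max}$ is the largest condition number of a zero, which can be exponential in the bit size. Their smoothed bound under noise of size $\sigma$ is $O(d^{3/2}nN/\sigma)$.
* Beltrán and Shub [BS] proved that homotopies with cost logarithmic in the condition number exist, but gave no algorithm to find them.
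* Aldi, Gharibian and Rudolph [AGR] record finding a root of $n$ homogeneous equations in $n+1$ variables as an open problem. They define MHS as the class of total search problems reducible to approximately solving a multihomogeneous system with $D>0$, with bounded degrees and block sizes and up to exponentially small error. They prove that quantum SAT with a system of distinct representatives (SDR) is MHS-complete, and interpret this as intractability.

### New results

**Theorem 1.** There is a randomized algorithm that, given any system $f$ with $D>0$ and $\|f\|\le1$, an integer $b\ge1$ and $\eta\in(0,1)$, runs in time $\operatorname{poly}(n,d,b,1/\eta)$. Its output $x$ can be coupled with a random pair $(\tilde f,\zeta)$ such that:

1. $\|\tilde f-f\|\le2^{-b}$, and $\tilde f$ has exactly $D$ zeros, all nondegenerate;
2. given $\tilde f$, the point $\zeta$ is uniformly distributed on these zeros;
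3. $\operatorname{dist}(x,\zeta)\le2^{-b}$ with probability at least $1-\eta$.

In particular, a Las Vegas algorithm finds a point with $\max_i|f_i(x)|\le\varepsilon$ in expected time $\operatorname{poly}(n,d,\log(1/\varepsilon))$.

No genericity or conditioning is assumed, and the zero set of $f$ may be infinite.

For linear forms $\lambda=(\lambda_1,\dots,\lambda_r)$ on the blocks, define the square affine system
$$f^\lambda(z)=\big(f(z),\,\lambda_1(z_1)-1,\dots,\lambda_r(z_r)-1\big).$$
For $x\in S$, write $f^x$ when $\lambda_k=\langle\cdot,x_k\rangle$. Following Smale, call $x$ an *approximate zero* if the Newton iterates $x^{(l)}$ for $f^x$, started at $x$, satisfy $\|x^{(l)}-z\|\le2^{1-2^l}\|x-z\|$ for some zero $z$.

The *condition number* of a zero $\zeta$ is $\mu(f,\zeta)=\|Df^\zeta(\zeta)^{-1}\|\in[1,\infty]$. For $0<\alpha\le 1$, let $\mu_\alpha(f)$ be the least number such that at least $\alpha D$ zeros have condition number at most $\mu_\alpha(f)$.

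**Theorem 2 (logarithmic dependence on the condition number).** Let $D>0$ and $\|f\|\le1$. Given $\alpha$ and $b$, a Las Vegas algorithm finds an approximate zero of $f$, within $2^{-b}$ of a true zero, in expected time $\operatorname{poly}(n,d,b,1/\alpha,\log\mu_\alpha(f))$.

**Theorem 3 (Smale's problem in the worst case).** Let $f$ consist of $n$ homogeneous polynomials in $n+1$ variables, of degrees between $1$ and $d$, with Gaussian integer coefficients of modulus at most $2^\beta$.

1. If $f$ has at least $\alpha D$ nondegenerate zeros, a Las Vegas algorithm finds an approximate zero, within $2^{-b}$ of a true zero, in expected time $\operatorname{poly}(n,d,\beta,b,1/\alpha)$.
2. Suppose all zeros are nondegenerate. Then in time $\operatorname{poly}(n,d,\beta,b,1/\eta)$ one can output a point that, with probability at least $1-\eta$, is within $2^{-b}$ of a uniformly distributed zero of $f$.

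**Corollary 4.** Every problem in MHS is solvable in zero-error randomized polynomial time. For quantum SAT with a weighted SDR, on qudits of any dimensions, a product state of energy at most $\varepsilon$ can be found in expected time polynomial in the input size and $\log(1/\varepsilon)$.

The exponents are large, and we do not optimize them. We do not derandomize the algorithm. For arbitrary degenerate systems we obtain a small residual, which need not imply proximity to an exact zero.

### Ideas and credit

There are three ideas.

1. A homotopy has exponentially many branch points, but only polynomially many *per sheet*. A random solution path is therefore holomorphic in a sector of inverse-polynomial aperture, however ill-conditioned it is.
2. On such a path, extrapolation of order $q$ predicts the next point with exponentially small error in $q$. Ill-conditioning then costs only order and precision, and both are logarithmic in the condition number.
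3. On a product of projective spaces, we introduce the equations one at a time. Alexandrov's inequality supplies an order that keeps the number of branch points per sheet small.

Counting critical values to find good sectors goes back to Smale's univariate analysis [S1]; see also [KMS]. Random rays and products of linear forms as start systems are standard [MS]. So are equation-by-equation homotopies [HSW] and high-order predictors [TVV].

## 2. A random path extends to a wide sector

**Lemma 5.** Let $C$ be a compact Riemann surface, possibly disconnected. Let $\varphi:C\to\mathbb P^1$ be holomorphic, nonconstant on each component, of degree $D$, and unramified over $0$. Let $R=\sum_p(e_p-1)$ be its total ramification, let $P\subset C$ be finite, and let $M\ge2$ be an integer.

Choose $\zeta\in\varphi^{-1}(0)$ and $\theta\in[0,2\pi)$ uniformly and independently. With probability at least
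$$1-\frac{2R+|P|}{MD},$$
the local inverse of $\varphi$ at $\zeta$ continues holomorphically to the sector $\Omega_\theta=\{s\ne0:|\arg s-\theta|<\pi/M\}$ and omits $P$ there.

*Proof.* Condition on $\theta$ modulo $2\pi/M$. This leaves $M$ disjoint sectors and $MD$ equally likely pairs of a sector and a point $\zeta$.

Let $\Omega$ be one of the sectors and $U$ a component of $\varphi^{-1}(\Omega)$. The map $U\to\Omega$ is proper, say of degree $m$. Exactly $m$ of the local inverses over $0$ send the tip of $\Omega$ into $U$. Since $\Omega$ is a topological disc and $U$ is connected and noncompact, Riemann–Hurwitz shows that the ramification in $U$ is
$$R_U=m-\chi(U)\ge m-1.$$
If $m=1$ and $U\cap P=\emptyset$, the corresponding pair has the required property. Otherwise $m\le2R_U+|U\cap P|$. Summing over all sectors and components shows that at most $2R+|P|$ pairs fail. ∎

**Remark.** The lemma applies to any holomorphic bundle $E$ of rank $n$ with $c_n(E)>0$ on a compact complex $n$-fold $Y$. Suppose that $G$ has only nondegenerate zeros, that every member of the pencil $G+sF$ has finitely many zeros, and that its zero curve $C\subset Y\times\mathbb P^1$ is cut out transversally. With $\mathsf h$ the class pulled back from a point of $\mathbb P^1$, we have $[C]=c_n(E)+\mathsf h\,c_{n-1}(E)$ and $K_C=(K_Y+c_1(E)+(n-2)\mathsf h)|_C$. Hence
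$$\frac RD=n+\frac{(K_Y+c_1(E))\,c_{n-1}(E)}{c_n(E)}.$$
So the aperture depends only on Chern numbers. For $\bigoplus\mathcal O(d_i)$ on $\mathbb P^n$ this ratio is at most $n^2d$. On products of projective spaces it can be exponential, which is why we need the next section.

## 3. Ordering the equations

Let $H_k$ be the hyperplane class of the $k$th factor, and put $L_i=\sum_kd_{ik}H_k$. Let $A$ be the $n\times n$ matrix whose row $a_i$ lists each $d_{ik}$ exactly $n_k$ times. Then
$$D=L_1\cdots L_n=\operatorname{per}A\Big/\prod_kn_k!.$$
Define
$$W_{ij}=\frac1D\,L_i\prod_{l\ne j}L_l=\frac{\operatorname{per}(A\text{ with row }j\text{ replaced by }a_i)}{\operatorname{per}A}.$$

We use two published results.

* **Alexandrov's inequality** (see [vL]). Let $Q(u,v)$ be the permanent as a function of two rows, the other rows being fixed and nonnegative. Then $Q(u,v)^2\ge Q(u,u)Q(v,v)$ for all nonnegative $u,v$.
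* **Jerrum–Sinclair–Vigoda** [JSV]. The permanent of a nonnegative matrix has a fully polynomial randomized approximation scheme. Choosing $\pi(1),\pi(2),\dots$ successively, one can therefore sample a permutation $\pi$ with probability proportional to $\prod_iA_{i\pi(i)}$, up to total variation error $\eta$, in time polynomial in the input size and $1/\eta$.

**Lemma 6.** In time $\operatorname{poly}(n,d,1/\eta)$, and with probability at least $1-\eta$, one can renumber the equations so that
$$W_{ij}\le8\qquad\text{for all }i\le j.\tag{1}$$

*Proof.* We first show that
$$W_{ij}W_{jl}\le2W_{il},$$
an inequality of reverse Khovanskii–Teissier type (cf. [LX]). It is trivial for $j=l$, because $W_{jj}=1$.

For $j\ne l$, let $Q$ vary rows $j$ and $l$ of $A$, and take $u=ta_i+a_l/t$ with $t>0$. Then
$$Q(u,a_j)^2\ge Q(u,u)Q(a_j,a_j)\ge2Q(a_i,a_l)Q(a_j,a_j).$$
Dividing by $(\operatorname{per}A)^2$ gives $(tW_{il}+1/t)^2\ge2W_{ij}W_{jl}$. The infimum of the left side over $t$ is $4W_{il}$, which proves the inequality.

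The relation $W_{ij}>2$ is therefore transitive. It is also irreflexive, so it has no cycles. Compute estimates $\hat W_{ij}$ that are correct within a factor $2$. Every pair with $\hat W_{ij}>4$ belongs to this relation, so we can renumber so that $i>j$ for all such pairs. This gives (1). ∎

For $r=1$ we have $W_{ij}=d_i/d_j$. It then suffices to sort by degree, and [JSV] is not needed anywhere.

## 4. Random forms

For $a=0,\dots,n$, put
$$v_a(x_k)=\sum_{t=0}^{n_k}a^tx_{k,t},\qquad v_a^e(x)=\prod_kv_a(x_k)^{e_k},$$
with $0^0=1$. A *random form* of multidegree $e$ is $p=\sum_{a=0}^ny_av_a^e$, where the $y_a$ are independent and uniform in the unit square of $\mathbb C$. It has only $n+1$ random coefficients.

Let $\nu=(n+1)^{n+1}$ and $\kappa=\nu^{-n-1}$. For every $x\in S$ there is an $a$ with
$$\kappa\le|v_a(x_k)|\le1/\kappa\qquad\text{for all }k.\tag{2}$$
The upper bound holds for every $a$. For the lower bound, a Vandermonde matrix on $n_k+1$ of the nodes has norm at most $\nu$ and a nonzero integer determinant. Its least singular value is thus at least $\nu^{-n}$. So block $k$ excludes at most $n_k$ values of $a$, and at most $n$ values are excluded in total.

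For a random form of total degree at most $d$ and a fixed $x\in S$, it follows that $p(x)$ has density at most $\kappa^{-2d}$. We have
$$\|p\|\le2(n+1)\kappa^{-d},\qquad\Pr(|p(x)|\le\delta)\le\pi\kappa^{-2d}\delta^2.\tag{3}$$

At a zero $x\in S$ of a system $F$, put $T_x=\bigoplus_k x_k^\perp$ and $J(F,x)=|\det DF(x)|_{T_x}|$. If $z_k=x_k/\lambda_k(x_k)$, then
$$|\det DF^\lambda(z)|=J(F,x)\prod_k|\lambda_k(x_k)|^{\,n_k+1-\sum_id_{ik}},\tag{4}$$
where the $d_{ik}$ are the degrees of $F$. Indeed, by Euler's identity $DF(x)$ annihilates each radial direction, so $|\det DF^\lambda(x)|=J(F,x)\prod_k|\lambda_k(x_k)|$. Rescaling the blocks gives (4). The absolute values of the exponents in (4) sum to at most $3nd$.

**Lemma 7.** Let $F_i=G_i+\sigma_ip_i$ for $1\le i\le n$. Here the $G_i$ are fixed forms of total degree at most $d$, the $p_i$ are independent random forms of the same multidegrees, and $|\sigma_i|\ge\sigma>0$. Then
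$$\Pr\big(F\text{ has a zero with }J\le\delta\big)\le c\,\sigma^{-2n}\delta^2,\qquad c=2^{\operatorname{poly}(n,d)}.$$
Almost surely, all zeros of $F$ are nondegenerate and any $n-1$ of the $F_i$ intersect transversally.

*Proof.* Fix $a$, and condition on all coefficients except the vector $y\in\mathbb C^n$ of coefficients of the $v_a^{d_i}$. On the $n$-dimensional affine space $\Lambda_a=\{z:v_a(z_k)=1\text{ for all }k\}$ we have
$$F_i=\sigma_i(y_i-Y_i),$$
where $Y:\Lambda_a\to\mathbb C^n$ is a fixed polynomial map.

Suppose a zero $x$ satisfies (2) for this $a$ and has $J\le\delta$. Let $z\in\Lambda_a$ represent it, and take $\lambda_k=v_a$ in (4). Since $\|v_a\|\ge1$, we have $|\det DF^\lambda(z)|\ge\sigma^n|\det DY(z)|$. Hence
$$y=Y(z),\qquad\|z\|\le\sqrt n/\kappa,\qquad|\det DY(z)|\le\sigma^{-n}\kappa^{-3nd}\delta.$$
By the area formula, the image under $Y$ of the set defined by these two inequalities has volume at most $(\pi e)^n\kappa^{-2n}(\sigma^{-n}\kappa^{-3nd}\delta)^2$. The vector $y$ has density at most $1$. Summing over $a$ proves the bound.

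Letting $\delta\to0$ gives nondegeneracy. Sard's theorem, applied to $n-1$ components of $Y$, gives transversality. ∎

## 5. Local estimates for Newton's method

Let $\mathbb B(z,\rho)$ denote a closed ball. Call a zero $z$ of a holomorphic map $\Phi:V\to\mathbb C^{n+r}$ *$K$-regular*, where $K\ge1$, if $\|D\Phi(z)^{-1}\|\le K$ and $\|D^2\Phi\|\le K$ on $\mathbb B(z,1/K)$.

**Lemma 8.** Let $z$ be a $K$-regular zero of $\Phi$.

(a) If $\|x-z\|\le1/(4K^2)$, then $\|D\Phi(x)^{-1}\|\le2K$, and the Newton iterate $x'$ satisfies $\|x'-z\|\le K^2\|x-z\|^2$. In particular, $z$ is the only zero in this ball. For $\omega\le1/(4K^2)$, a run of $O(\log(1/\omega))$ Newton steps from $x$, each computed with error at most $\omega/2$, ends within $\omega$ of $z$.

(b) Suppose $\Psi$ is holomorphic, $\Psi,D\Psi,D^2\Psi$ are bounded by $K$ on $\mathbb B(z,1/K)$, and $|s|\le1/(64K^4)$. Then $\Phi+s\Psi$ has exactly one zero in $\mathbb B(z,1/(4K^2))$. This zero is $2K$-regular and lies within $2K^2|s|\le1/(32K^2)$ of $z$.

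*Proof.* (a) A Neumann series bounds the inverse. Taylor's formula then gives $\|x'-z\|\le2K\cdot\frac K2\|x-z\|^2$. An inexact step therefore turns an error $e$ into one of at most $e/4+\omega/2$.

(b) On the ball, the map $x\mapsto x-D\Phi(z)^{-1}(\Phi+s\Psi)(x)$ has derivative of norm at most $\frac14+K^2|s|\le\frac12$. It moves $z$ by at most $K^2|s|$. The contraction principle gives the zero and the distance bound, and a Neumann series gives regularity. ∎

Cauchy's estimates, Cramer's rule and (4) give the following criterion.

> **(R)** Let $x\in S$ be a zero of a system $F$, and let $T\ge2$ bound $\|F\|$, all $\|\lambda_k\|$ and all $1/|\lambda_k(x_k)|$. Then the corresponding zero of $F^\lambda$ is $K$-regular with $K=T^{\operatorname{poly}(n,d)}\max(1,1/J(F,x))$.

In this situation, a Newton step as in Lemma 8(a) can be computed in time $\operatorname{poly}(n,d,\log(TK/\omega))$. Evaluate the map to that many bits, approximate its derivative by difference quotients, solve the resulting rational linear system exactly, and round.

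## 6. The paths

Draw the following independently:

* random forms $p_i$ of multidegree $d_i$;
* for each $i$ and $k$, a list of $d_{ik}$ random linear forms in block $k$;
* one random linear form $\lambda_k$ in each block;
* uniform angles $\theta_1,\dots,\theta_n$.

Let $g_i$ be the product of all the linear forms listed for $i$. It has multidegree $d_i$. Put
$$\tilde f_i=f_i+\sigma p_i,\qquad\sigma=\frac{2^{-b}\kappa^d}{2(n+1)}.$$
By (3), $\|\tilde f-f\|\le2^{-b}$.

A *selection of level $j$* is a tuple $\tau=(\ell_{j+1},\dots,\ell_n)$, where $\ell_i$ is one of the linear factors of $g_i$, identified by its position in the list. There are at most $d^n$ selections of each level. Put
$$F_\tau=(\tilde f_1,\dots,\tilde f_j,\ell_{j+1},\dots,\ell_n),\qquad Z_j=\{(\tau,x):\tau\text{ has level }j,\ x\in X,\ F_\tau(x)=0\}.$$

The following hold almost surely.

* All these zeros are nondegenerate, by Lemma 7. The Bézout numbers of the $F_\tau$ of a given level sum to $D$, so $|Z_j|=D$.
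* At $(\tau,x)\in Z_j$, no $\lambda_k$ vanishes. For $j<n$, neither does $\tilde f_{j+1}$, nor any factor of $g_{j+1}$ other than $\ell_{j+1}$. This is because these forms are independent of $F_\tau$ and their values have densities.

Fix $j\ge1$. For $\tau$ of level $j$, Lemma 7 shows that
$$C_\tau=\{\tilde f_1=\dots=\tilde f_{j-1}=\ell_{j+1}=\dots=\ell_n=0\}$$
is almost surely a transversally cut out curve, possibly empty. Both $g_j$ and $\tilde f_j$ have finitely many zeros on it, so $\varphi_j=-g_j/\tilde f_j$ is a meromorphic function there. Let $C_j$ be the **disjoint** union, over all $\tau$, of the components of $C_\tau$ on which $\varphi_j$ is nonconstant.

**Proposition 9.** Almost surely, $\varphi_j:C_j\to\mathbb P^1$ has degree $D$ and is unramified over $0$ and $\infty$, with fibres $Z_{j-1}$ and $Z_j$ respectively. If (1) holds, its total ramification is at most $8nD$, and at most $8nD$ points of $C_j$ are zeros of some $\lambda_k$.

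*Proof.* By the two properties above, the zeros of $g_j$ and of $\tilde f_j$ on $C_\tau$ are simple and disjoint. At a zero of $g_j$, exactly one factor $\ell_j$ vanishes. This identifies the two fibres and gives the degree.

Each $H_k$ has nonnegative degree on every curve, and $\sum_\tau[C_\tau]=\prod_{l\ne j}L_l$. So (1) gives
$$L_i\cdot C_j\le W_{ij}D\le8D\qquad(i\le j).\tag{5}$$

Let $m_k$ be the number of entries of $\tau$ in block $k$. If $C_\tau\neq\emptyset$, transversality forces $m_k\le n_k$. By adjunction, the canonical class of $C_\tau$ is the restriction of
$$\sum_{i<j}L_i-\sum_k(n_k+1-m_k)H_k.$$
Thus $\deg K_{C_j}\le8(j-1)D$. Riemann–Hurwitz gives $R=\deg K_{C_j}+2D\le8nD$.

Each component of $C_j$ contains a point of $Z_j$, so no $\lambda_k$ vanishes identically on a component. If $d_{ik}>0$ for some $i\le j$, then (5) shows that $\lambda_k$ has at most $H_k\cdot C_j\le L_i\cdot C_j\le8D$ zeros.

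Otherwise, block $k$ occurs in none of the first $j$ equations. Nondegeneracy at a point of $Z_j$ then forces $\tau$ to contain $n_k$ independent forms in block $k$. So $x_k$ is constant on each component, and $\lambda_k$ has no zeros. Summing over the $r\le n$ blocks finishes the proof. ∎

**The random path.** The set $Z_0$ corresponds to the selections with exactly $n_k$ forms in each block $k$. To sample it, draw $\pi$ with probability proportional to $\prod_iA_{i\pi(i)}$. Then choose uniformly a factor of each $g_i$ in the block of column $\pi(i)$. Every element of $Z_0$ has probability $\prod_kn_k!/\operatorname{per}A=1/D$. By [JSV], this distribution can be sampled in polynomial time with small total variation error.

Let $\zeta_0$ be exactly uniform on $Z_0$. Almost surely the ray $\arg s=\theta_j$ contains no critical value of $\varphi_j$, and lifting the ray gives a bijection $Z_{j-1}\to Z_j$. Let $\xi_j(s)$ be the lift starting at $\zeta_{j-1}$, and let $\zeta_j$ be its endpoint.

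Given the forms, each $\zeta_j$ is uniform on $Z_j$ and independent of the later angles. Since $Z_n$ is the zero set of $\tilde f$, the choice $\zeta=\zeta_n$ satisfies parts 1 and 2 of Theorem 1.

**These are Newton paths.** Where $g_j\ne0$, transport the $j$th summand of the bundle from $x$ to $x_0$ by multiplying by $g_j(x_0)/g_j(x)$. Use any transport on the other summands. Along $\xi_j$, the only nonzero component of $F_\tau$ is $\tilde f_j=-g_j/s$. So at $x(t)=\xi_j(s_0/(1-t))$, the residual transported to $x(0)$ equals $(1-t)F_\tau(x(0))$. This is the algebraic Newton path equation of [WS].

## 7. The algorithm and the proof of Theorem 1

The algorithm uses integers $M,L,q$, which are chosen below in that order. Put
$$h=\frac1{2Mq},\qquad\omega=4^{-q}.$$
To *correct* a point means to apply $O(q)$ Newton steps, each with error at most $\omega/2$.

**Algorithm.**

1. Order the equations by Lemma 6. Draw the data of §6 and sample $\zeta_0$, with selection $\tau_0=(\ell_1,\dots,\ell_n)$. Put $\tau_j=(\ell_{j+1},\dots,\ell_n)$. Solve the linear system $F_{\tau_0}^\lambda=0$ to accuracy $\omega$. This is the result of stage $0$.

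2. For $j=1,\dots,n$, perform stage $j$ as follows. Put
$$\Phi_s=(\tilde f_1,\dots,\tilde f_{j-1},\,g_j+s\tilde f_j,\,\ell_{j+1},\dots,\ell_n)^\lambda,\qquad w_m=-L+mh+\mathrm i\theta_j.$$
For $m=0,\dots,2L/h$, obtain $x^{[m]}$ by correcting a predicted point for the system $\Phi_{\exp w_m}$. For $m<q$, the predicted point is the result of stage $j-1$. For $m\ge q$, it is
$$\sum_{l=1}^q(-1)^{l+1}\binom ql\,x^{[m-l]}.\tag{6}$$
Finally, correct the last $x^{[m]}$ for the system $F_{\tau_j}^\lambda$. This is the result of stage $j$.

3. Output the result of stage $n$.

Put $\eta'=\eta/6$. In this section "polynomial" means $\operatorname{poly}(n,d,b,1/\eta)$, and *tame* means at most $2^{\text{polynomial}}$.

Except with probability $2\eta'$, the order satisfies (1) and the sampler agrees with the exactly uniform $\zeta_0$ under a suitable coupling. Each of Steps 1–4 discards a further event of probability at most $\eta'$.

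**Step 1: sectors.** Take $M=\lceil24n^2/\eta'\rceil$. Apply Lemma 5 and Proposition 9, conditionally on the forms, with $P$ the set of zeros of the $\lambda_k$. Each stage fails with probability at most $24n/M$. We may therefore assume that every $\xi_j$ extends holomorphically to $\Omega_{\theta_j}$, and that no $\lambda_k$ vanishes along the extension.

For a given stage, let $z(w)\in V$ be the representative of $\xi_j(e^w)$ with $\lambda_k(z_k)=1$ for all $k$. It is holomorphic on the strip $|\operatorname{Im}w-\theta_j|<\pi/M$ and satisfies $\Phi_{\exp w}(z(w))=0$.

**Step 2: endpoints.** Apply Lemma 7 and (3), with a union bound over all levels, selections and zeros. There is $\delta_0\le1$, with $1/\delta_0$ tame, such that except with probability $\eta'$ the following quantities are at least $\delta_0$ at every $(\tau,x)$ in every $Z_j$:

* $J(F_\tau,x)$;
* all $|\lambda_k(x_k)|$;
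* for $j<n$, the moduli of the unselected factors of $g_{j+1}$.

Replacing $\ell_{j+1}$ by $g_{j+1}$ multiplies $J$ by the product of these moduli, so it leaves $J\ge\delta_0^d$. By (R), there is a tame $K_0$ such that, in every stage, the initial point is a $K_0$-regular zero of both $\Phi_0$ and $F^\lambda_{\tau_{j-1}}$, and the final point is a $K_0$-regular zero of $F_{\tau_j}^\lambda$. Enlarge $K_0$ so that it also bounds $\tilde f_j$, $g_j$ and their first two derivatives within distance $1$ of these points.

Choose a polynomial $L\ge1$ with $e^{1-L}\le1/(64K_0^4)$. Apply Lemma 8(b) to $g_j+s\tilde f_j$ near $s=0$, and to $\tilde f_j+s^{-1}g_j$ near $s=\infty$. By continuity, the zeros it provides are those on our path. Since $qh\le1$, we obtain:

> **(E)** For $m<q$, the zero $z(w_m)$ is $2K_0$-regular and within $1/(32K_0^2)$ of the initial point. The last $z(w_m)$ is within $1/(32K_0^2)$ of the final point.

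**Step 3: size of the path.** Put $\rho=1/M$ and
$$\Pi_j=\{w:|\operatorname{Re}w|\le L+1,\ |\operatorname{Im}w-\theta_j|\le2\rho\}.$$
Using unit representatives, define
$$I=\sum_j\sum_k\int_{\Pi_j}\log^+\frac1{|\lambda_k(\xi_j(e^w))|}\,d\mathrm{Area}(w),$$
where $j$ ranges over the stages for which $\xi_j$ extends to $\Omega_{\theta_j}$ as a map into $C_j$.

The paths $\xi_j$ and this range of $j$ do not depend on $\lambda$. Integrating the tail bound (3) shows that each integrand has expectation at most $\operatorname{poly}(n,d)$ over $\lambda$. So $\mathbb EI$ is polynomial. By Markov's inequality, $I$ is polynomially bounded except with probability $\eta'$.

On the event of Step 1, the integrand equals $\log^+\|z_k(w)\|$, which is subharmonic. If $w$ is within $\rho$ of the segment $[-L,L]+\mathrm i\theta_j$, then the disc of radius $\rho$ about $w$ lies in $\Pi_j$. The sub-mean value inequality gives $\log^+\|z_k(w)\|\le I/(\pi\rho^2)$. Thus there is a polynomial $B\ge 0$ with
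$$\|z(w)\|\le2^B\qquad\text{within distance }\rho\text{ of the segment.}\tag{7}$$
Note that $B$ does not depend on $q$.

**Step 4: conditioning at the nodes.** Condition on $\theta_j$ and $g_j$. For each fixed selection and node, Lemma 7 applies to the system at that node, with all amplitudes at least $e^{-L}\sigma$. So the probability that any of these systems, in any stage, has a zero with $J\le2^{-q/4}$ is at most
$$n\,(4LMq+1)\,d^n\,c\,(e^L/\sigma)^{2n}\,2^{-q/2}.\tag{8}$$
Outside this event, (R) and (7) show that each $z(w_m)$ is $K$-regular with
$$K=K_12^{q/4},$$
where $K_1\ge2K_0$ is tame and independent of $q$.

Now choose a polynomial $q$ so large that (8) is at most $\eta'$ and $2^{q/2}\ge2^{B+3}K_1^2$. Then
$$\omega\le2^{B+1-q}\le\frac1{4K^2},\qquad\omega\le\frac1{32K_0^2}.\tag{9}$$

**Step 5: tracking.** Assume that stage $j$ begins within $\omega$ of its initial point. We show by induction on $m$ that $\|x^{[m]}-z(w_m)\|\le\omega$.

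For $m<q$, (E) and (9) put the predicted point within $1/(16K_0^2)$ of a $2K_0$-regular zero. So Lemma 8(a) applies.

Let $m\ge q$. If (6) were formed from the exact values $z(w_{m-l})$, its error would be the $q$th backward difference of $z$. This difference is $h^q$ times an average of $z^{(q)}$ over part of the segment. By (7) and Cauchy's estimate, its norm is at most
$$h^q\,q!\,2^B\rho^{-q}\le2^B(hq/\rho)^q=2^{B-q}.$$
The errors in the previous points add at most $2^q\omega=2^{-q}$. By (9), the predicted point is within $1/(4K^2)$ of $z(w_m)$. Lemma 8(a) completes the induction.

By (E) and Lemma 8(a), the final correction ends within $\omega$ of the final point of the stage. Induction on $j$ now shows that the output is within $\omega$ of the representative $z$ of $\zeta_n$. We have $\|z_k\|\ge1/\|\lambda_k\|$, and $\|\lambda_k\|$ is tame. So a sufficiently large polynomial $q$ also ensures $\operatorname{dist}(x,\zeta_n)\le2^{-b}$. This proves part 3.

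**Cost.** There are $O(nLMq^2)$ Newton steps, each of polynomial cost by §5. The continuous random parameters enter only through approximate evaluations. The algorithm therefore reads only polynomially many of their binary digits, and these are fair coin flips. If a matrix is singular, or a number exceeds the size guaranteed above, the algorithm stops and returns an arbitrary point. Hence its running time is always polynomial.

Finally, Cauchy's estimate shows that each $f_i$ is $2^d$-Lipschitz on the product of unit balls. A successful run thus has $|f_i(x)|\le(2^d+1)2^{-b}$. Take $\eta=1/2$ and choose $b$ so that this bound is at most $\varepsilon/2$. Repeat until the residual is verified to be at most $\varepsilon$. ∎

## 8. Consequences

### Proof of Theorem 2

Let $C_0=2^{\operatorname{poly}(n,d)}\ge2^{10}$ bound the values and first two derivatives, within distance $1$ of $S$, of every system of norm at most $1$. For $t\ge1$ put $K=2^tC_0$. Call a zero of $f$ *$t$-good* if its condition number is at most $2^t$. A $t$-good zero $\zeta$ is a $K$-regular zero of $f^\zeta$.

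**Matching.** Suppose $\|\tilde f-f\|\le2^{-b'}\le K^{-8}$. By Lemma 8(b), each $t$-good zero of $f$ has a zero of $\tilde f$ within distance $2K^22^{-b'}$. This assignment is injective. Otherwise two distinct $t$-good zeros would be within distance $4K^{-6}$, hence within $8K^{-6}$ in the chart at either one, contradicting Lemma 8(a).

Suppose there are at least $\alpha D$ zeros that are $t$-good. Run Theorem 1 with precision $b'$ and $\eta=\alpha/2$. By uniformity, with probability at least $\alpha/2$ its output is within $3K^22^{-b'}$ of a $t$-good zero.

**Certification.** Put $\varepsilon=2^{-b}K^{-6}$, and choose $b'$ so that $3K^22^{-b'}\le\varepsilon/K^2$. Test the normalized output $x\in S$ for
$$\|f(x)\|\le\varepsilon,\qquad\|Df^x(x)^{-1}\|\le K.\tag{10}$$
A point within $\varepsilon/K^2$ of a $t$-good zero satisfies both inequalities with a factor $2$ to spare. A finite-precision test can therefore accept all such points, while accepting only points that satisfy (10).

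If (10) holds, then $x$ is a $K$-regular zero of $f^x-f^x(x)$. Apply Lemma 8(b) with the constant map $\Psi=f^x(x)/\varepsilon$ and $s=\varepsilon$. It gives a $2K$-regular zero $z$ of $f^x$ with $\|z-x\|\le2^{1-b}K^{-4}$. By Lemma 8(a), $x$ is an approximate zero, and it is within $2^{-b}$ of $z$.

Run this procedure for $t=1,2,\dots$ until the test accepts. Round $t$ costs $\operatorname{poly}(n,d,b,t,1/\alpha)$. Once $t\ge\log_2\mu_\alpha(f)$, each round succeeds with probability at least $\alpha/2$. This gives the stated expected time. ∎

For $r=1$, after enlarging $C_0$, the output is also an approximate zero for the projective Newton method, by the $\gamma$-theorem [BC, Theorem 2.2].

### Proof of Theorem 3

Let $\operatorname{ht}$ be the absolute logarithmic Weil height. We use the arithmetic Bézout inequality [KPS, Corollary 2.11 and the inequality following it] in this form. Take $n$ polynomials in $n$ variables, of degrees at most $d_1,\dots,d_n$, with Gaussian integer coefficients of modulus at most $2^\beta$. Then their isolated zeros satisfy
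$$\sum_z\operatorname{ht}(z)\le D\,\big(n\beta+2n\log(n+1)\big).$$

Fix a standard chart $x_a=1$. Let $Y$ be the set of nondegenerate zeros in this chart, and let $\Delta$ be the Jacobian determinant of the dehomogenized system. The polynomial $\Delta$ has degree at most $nd$ and Gaussian integer coefficients whose moduli sum to at most $2^{\operatorname{poly}(n,d,\beta)}$. Hence
$$\operatorname{ht}(\Delta(z))\le nd\operatorname{ht}(z)+\operatorname{poly}(n,d,\beta).$$

For an algebraic number $\gamma\ne0$, the average of $\log^+|1/\gamma'|$ over its conjugates $\gamma'$ over $\mathbb Q(\mathrm i)$ is at most $\operatorname{ht}(1/\gamma)=\operatorname{ht}(\gamma)$. The set $Y$ is stable under conjugation over $\mathbb Q(\mathrm i)$, and $|Y|\le D$. Therefore
$$\sum_{z\in Y}\log^+\frac1{|\Delta(z)|}\le\sum_{z\in Y}\operatorname{ht}(\Delta(z))\le D\operatorname{poly}(n,d,\beta).$$

Put $\hat f=2^{-\beta}(n+1)^{-d}f$, so that $\|\hat f\|\le1$. Each projective zero $\zeta$ has a standard chart in which all its coordinates have modulus at most $1$. In that chart, (4) and Cramer's rule give
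$$\log\mu(\hat f,\zeta)\le\log^+(1/|\Delta(z)|)+\operatorname{poly}(n,d,\beta).$$
Summing over the $n+1$ charts yields
$$\sum_{\zeta\text{ nondegenerate}}\log_2\mu(\hat f,\zeta)\le D\,\Gamma,\qquad\Gamma=\operatorname{poly}(n,d,\beta).$$
The terms are nonnegative, so at most $D\Gamma/t$ nondegenerate zeros fail to be $t$-good.

For part 1, this gives $\log_2\mu_{\alpha/2}(\hat f)\le2\Gamma/\alpha$, and Theorem 2 applies.

For part 2, take $t=\lceil2\Gamma/\eta\rceil$. Apply Theorem 1 to $\hat f$ with failure probability $\eta/2$ and with $b'$ as in the proof of Theorem 2. The matching constructed there covers all but $\eta D/2$ zeros. Extend it to a bijection between the zeros of $\hat f$ and those of its perturbation. The partner of $\zeta$ is then a uniform zero of $f$, and with probability at least $1-\eta$ it is within $2^{-b}$ of the output. ∎

### Proof of Corollary 4

The defining problem of MHS asks for a point of small residual for an explicitly given multihomogeneous system with $D>0$, where $\log(1/\varepsilon)$ is polynomially bounded. After rescaling the equations, this is the last assertion of Theorem 1.

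For quantum SAT, a product state on qudits of dimensions $n_k+1$ is a point of $X$. A rank-one clause is a multilinear form in the blocks on which it acts, and its energy is the squared modulus of that form. A weighted SDR assigns each clause to one of its qudits, with at most $n_k$ clauses assigned to qudit $k$. Add linear equations in block $k$ until exactly $n_k$ equations are assigned to it. The resulting system is square and has $\operatorname{per}A>0$, so Theorem 1 applies. ∎
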